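\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ph}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\SC}{\mathscr{C}}
\newcommand{\SK}{\mathscr{K}}
\newcommand{\SM}{\mathscr{M}}
\newcommand{\SN}{\mathscr{N}}
\newcommand{\SR}{\mathscr{R}}
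\newcommand{\SU}{\mathscr{U}}
\newcommand{\GZ}{\mathrm{GZ}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{Hyperplane Galois orders and the Hodge theory of Gelfand-Zeitlin modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach principal Galois orders to a discrete Euclidean group and an arbitrary invariant arrangement of real hyperplanes. Quantized Coulomb branches of cotangent type, among them $U(\mathfrak{gl}_n)$, arise when the hyperplanes come from the weights of a representation. Their Gelfand-Zeitlin modules are governed by the decomposition theorem for perverse sheaves.

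We prove that the same structure is present for every arrangement, although in general no variety is available. Each block of Gelfand-Zeitlin modules is positively graded, and the weight spaces of simple modules satisfy the hard Lefschetz theorem. The polynomial representation has an explicit Jantzen filtration with semisimple layers, and these layers contain every simple module.

As a consequence the weight multiplicities are the coefficients of a canonical basis, and they do not change under isotopy of the arrangement. The proof replaces the weak Lefschetz theorem by the divergence theorem, applied to gradients of Hodge determinants.
\end{abstract}

\maketitle

\subsubsection*{Notation}

Linear forms have degree $2$, and $\dim_qM=\sum_iq^i\dim M^i$. We write $\rad$ for the graded Jacobson radical and $F\triangle F'$ for the symmetric difference of two sets. For an operator $T$ between Euclidean spaces, $T^\dagger$ is the adjoint and $\|T\|^2=\tr(T^\dagger T)$. The value of a function at $\la$ is subtracted when we write $x-\la$ for coordinates centered at $\la$.

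\section{Introduction}

\subsection{Galois orders}
Gelfand-Zeitlin modules were defined in \cite{DFO}, and Futorny and Ovsienko \cite{FO10,FO14} introduced Galois orders as the rings over which to study them. Hartwig \cite{H} singled out the principal Galois orders and constructed many of them from reflection groups and difference operators. Extending \cite{EMV}, he found a simple module in each fiber by means of the polynomial representation; see also \cite{FGRZ}. The main problem, as formulated in \cite{W19}, is to find all simple modules over a principal Galois order and their weight multiplicities.

For the quantized Coulomb branch \cite{BFN} of a reductive group and a representation, Webster \cite{W19} gave a geometric answer; see \cite{KTWWY} for $U(\mathfrak{gl}_n)$. A block is described by the direct images of constant sheaves on certain vector bundles over a flag variety. By the decomposition theorem the block is positively graded, and its simple modules form a dual canonical basis.

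The difference operators that define a Coulomb branch make sense for \emph{any} Weyl-invariant multiset of weights. Most such multisets are not characters, and then the vector bundles do not exist. We show that the answer is nevertheless the same.

Our data are a discrete group $G$ of isometries of a Euclidean space $V$, a set of reflections in $G$, whose fixed hyperplanes we call \emph{mirrors}, and an invariant arrangement of \emph{walls} with complex parameters. A chamber $C$ of the arrangement and a suitable finite subgroup $K\subseteq G$ give a \emph{hyperplane Galois order} $\SU$ over $\Ga=\C[V]^K$ (Definition \ref{def:order}). For $\la\in V_\C$ let $\GZ_\la(\SU)$ be the category of $\SU$-modules on which $\Ga$ is locally finite, with weights in the image of the orbit $G\la$. Every Gelfand-Zeitlin module is a direct sum of modules from these categories.

\begin{Theorem}\label{thm:I}
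Let $\SU$ be any hyperplane Galois order and let $\la\in V_\C$.
\begin{enumerate}[{\rm (i)}]
\item $\GZ_\la(\SU)$ is equivalent to the category of locally nilpotent modules over a graded algebra $B=\bigoplus_{i\ge0}B^i$, finite over its center, with $B^0\cong\C\times\cdots\times\C$.
\item Let $K=1$ and let $S$ be a simple Gelfand-Zeitlin module. The generalized weight space $S_\la$ has a grading such that, for every $\xi\in C$ lying on no mirror, the element $\eta=\langle\xi-\RE\la,\,x-\la\rangle$ of $\Ga$ gives isomorphisms
\[\eta^d:S_\la^{-d}\overset{\sim}{\longrightarrow}S_\la^{d},\qquad d\ge0.\]
\end{enumerate}
\end{Theorem}

The orders with $K=1$ include the flag orders of \cite{W19}, and the simple modules for general $K$ are the spaces of $K$-invariants in theirs. Part (ii) says in particular that the graded dimension of $S_\la$ determines the Jordan form of $\eta$.

\subsection{Chamber algebras}
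Theorem \ref{thm:I} reduces to a statement about a finite real reflection group $W\subseteq O(V)$ and a finite $W$-invariant multiset of nonconstant affine functions $\ell_a$ on $V$, none of which defines a mirror. Let $\ph_a$ be the linear part of $\ell_a$, and for a chamber $C$ let $F(C)=\{a\mid\ell_a<0\text{ on }C\}$. The \emph{chamber algebra} $A$ is the real graded algebra generated by polynomials, by $W$, by wall-crossing operators and by divided differences (Section \ref{sec:local}). An $A$-module $M$ has a component $M(C)$ for each chamber.

Let $\bar R$ be the coinvariant algebra of $W$, and put
\begin{equation}\label{eq:intro}
M(C)=\bar R[h]\Big/\Big(h\prod_{a\in F(C)}(\ph_a+h)\Big),\qquad
N_k(C)=\frac{\ker h^{k+1}}{\ker h^k+h\ker h^{k+2}},
\end{equation}
where the kernels are taken in $M(C)$. The $N_k$ are $A$-modules. They are the layers of a filtration, which we call the Jantzen filtration, of the polynomial representation $M(C)/hM(C)=\bar R$. Our second main result is a decomposition theorem for $A$.

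\begin{Theorem}\label{thm:II}
For every $W$ and every such multiset the following hold.
\begin{enumerate}[{\rm (i)}]
\item Each $N_k$ is semisimple. Up to a shift, every graded simple $A$-module is a summand of some $N_k$. Call these summands \emph{normalized}.
\item Let $S$ be normalized and let $\xi\in C$ lie on no mirror. Then $\langle\xi,\cdot\rangle$ satisfies hard Lefschetz on $S(C)$. If $\xi$ is dominant, it satisfies the Hodge-Riemann relations for the form inherited from $N_k$.
\item If $P$ is the projective cover of a normalized simple module, then every composition factor of $\rad P$ is a normalized simple module shifted into strictly higher degree.
\end{enumerate}
\end{Theorem}

The group $W$ need not be crystallographic, and the forms $\ph_a$ need not be rational. When the $\ph_a$ are the weights of a representation, $A$ is a convolution algebra \cite{S,W16}, and (iii) is known through perverse sheaves. For a quiver it is the positivity behind the identification of projective modules over KLR algebras with the canonical basis \cite{VV,R}. Our proof of these cases uses no sheaves.

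\subsection{Weight multiplicities}
A weight $\la$ gives a chamber algebra $A$ and a finite group $G_\la=W\rtimes\Omega$. The simple modules $S$ over $A_\la=(\C\otimes A)\rtimes\Omega$ record the weight spaces of the simple Gelfand-Zeitlin modules. Normalize them so that $m_S(C)=\dim_qS(C)$ is invariant under $q\mapsto q^{-1}$. Let $P_S$ be the projective cover of $S$, and put $c_{SS'}=\dim_q\Hom(P_S,P_{S'})$. Fix points $\xi\in C$ and $\xi'\in C'$ off the mirrors, and for $g\in G_\la$ put
\[d(g)=|F(gC)\triangle F(C')|-2\,\#\{\text{mirrors of $W$ separating $g\xi$ from $\xi'$}\}.\]

\begin{Theorem}\label{thm:III}
With this notation:
\begin{enumerate}[{\rm (i)}]
\item We have $c_{SS'}\in\delta_{SS'}+q\N[[q]]$ and
\begin{equation}\label{eq:gram}
\sum_{S,S'}m_S(C)\,c_{SS'}\,m_{S'}(C')=(1-q^2)^{-\dim V}\sum_{g\in G_\la}q^{d(g)}.
\end{equation}
The classes $[P_S]$ are a canonical basis: up to sign they are the only self-dual classes whose norm lies in $1+q\Z[[q]]$.
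\item If $(C',\xi')=(C,\xi)$ and $d(g)\ge0$ for all $g$, then every $S(C)$ lies in degree zero, and
\[\sum_S(\dim S(C))^2=\#\{g\mid d(g)=0\}.\]
\item Let the functions $\ell_a$, including their linear parts, move in a connected continuous $G_\la$-equivariant family in which no wall is a mirror. If the collection of sets $F(C)$ is constant, then so are the number of simple modules and, up to relabeling, the polynomials $m_S(C)$.
\end{enumerate}
\end{Theorem}

As in the geometric case, we do not obtain a combinatorial list of the simple modules for every arrangement. They are the summands of the explicit semisimple modules induced from \eqref{eq:intro}. We do not treat Coulomb branches of noncotangent type.

\subsection{The method}
The ring $M(C)$ looks like the cohomology of a projective bundle over a flag variety. The main step is to prove the Hodge-Riemann relations for $h+\ep\eta$ on it, with $\eta$ dominant. They are easy for large $\ep$. If they failed as $\ep$ decreases, the gradients of certain Hodge determinants would define a nonzero vector field that is constant on chambers. We show that this field has nonpositive divergence, which is impossible. A second use of the same argument proves semisimplicity.

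The model for the theorem is the work of Elias and Williamson \cite{EW}, which follows de Cataldo and Migliorini \cite{dCM}. From Hodge theory we quote two results: the Hodge-Riemann relations for $\bar R$ \cite{EW}, and Lemma \ref{lem:layers}, due in this form to Amini, Huh and Larson \cite{AHL}. The computations in Lemma \ref{lem:potential} are versions of the curvature formulas for Hodge bundles \cite{Sch}. Projective bundle rings without geometry were studied for matroids in \cite{LP}. The category of chambers and the reduction to a stabilizer are adapted from Webster \cite{W16,W19}. Related algebras for double affine Hecke algebras appear in \cite{Liu}.

\section{Hyperplane Galois orders}

\subsection{The category of chambers}\label{sec:data}
Let $V$ be a Euclidean space, $\La=\C[V]$ and $L=\Frac\La$. Let $G$ be a discrete group of affine isometries of $V$, and let $\SR\subseteq G$ be a set of reflections closed under conjugation. For $t\in\SR$ choose a real affine function $\al_t$, with gradient of length one, that vanishes on the mirror of $t$. Put $\partial_t=\al_t^{-1}(1-t)\in L\ast G$.

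Let $\SA$ be a $G$-set with finitely many orbits. For $a\in\SA$ we are given a nonconstant real affine function $\ell_a$ and a number $m_a\in\C$, with $g(\ell_a)=\ell_{ga}$ and $m_{ga}=m_a$. The \emph{wall} of $a$ is $\{\ell_a=0\}$, and its \emph{label} is $f_a=\ell_a+m_a$. We assume:
\begin{align}
&\text{a bounded set meets the wall of $a$ for only finitely many $a$,}\tag{A1}\label{A1}\\
&\text{no wall is a mirror.}\tag{A2}\label{A2}
\end{align}
A \emph{chamber} is a component of the complement of the walls. Chambers are convex, so $C$ meets the mirror of $t$ iff $tC=C$. Put
\[F(C)=\{a\mid\ell_a<0\text{ on }C\},\qquad f_{C'C}=\prod_{a\in F(C')\setminus F(C)}f_a.\]

\begin{Definition}
The category $\SC$ has the chambers as objects. Its morphism spaces $\SC(C,C')\subseteq L\ast G$ are generated under sums and products by
\[p:C\to C\ \ (p\in\La),\qquad f_{C'C}:C\to C',\qquad g:C\to gC\ \ (g\in G),\qquad\partial_t:C\to C\ \ (tC=C).\]
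\end{Definition}

All these operators preserve $\La$. Fix $\xi\in C$ and $\xi'\in C'$ off the mirrors. Let $n(g)$ be the number of mirrors separating $g\xi$ from $\xi'$, and let $\Delta_g$ be the product of the corresponding $\al_t$.

\begin{Proposition}\label{prp:basis}
$\SC(C,C')$ has a left $\La$-basis $\{b_g\}_{g\in G}$ with
\[b_g\in f_{C',gC}\,\Delta_g^{-1}g+\sum_{n(g')<n(g)}Lg'.\]
\end{Proposition}

\begin{proof}
If $\SA=\emptyset$, this is the usual basis of the nil-Hecke ring $\SN$ of the Coxeter group $\langle\SR\rangle$ \cite{KK86}, extended by the stabilizer of an alcove. Hence, if $X=\sum x_gg\in\SN$ and $n(g)$ is maximal on the support of $X$, then $x_g\in\Delta_g^{-1}\La$.

In general, take a central variable $h$ and write $\tilde f$ for the products formed with the labels $f_a+h$. Let
\begin{equation}\label{eq:div}
\tilde\SC(C,C')=\Big\{\sum x_gg\in\SN[h]\ \Big|\ x_g\in\tilde f_{C',gC}\,L[h]\text{ for all }g\Big\}.
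\end{equation}
These spaces contain the lifts of the generators. They are closed under composition, because $\tilde f_{C''C}$ divides $\tilde f_{C''C'}\tilde f_{C'C}$.

By \eqref{A2}, a small perturbation of the segment from $g\xi$ to $\xi'$ meets the mirrors one at a time and away from the walls. Say it meets those of $t_1,\ldots,t_k$, in the chambers $C_1,\ldots,C_k$. Put
\[\tilde b_g=\tilde f_{C'C_k}\partial_{t_k}\tilde f_{C_kC_{k-1}}\cdots\partial_{t_1}\tilde f_{C_1,gC}\;g.\]
The segment crosses each wall at most once. So choosing the term $\al_t^{-1}$ in every $\partial_t$ gives $\tilde f_{C',gC}\Delta_g^{-1}g$. Any other choice gives a multiple of some $g'$ with $n(g')<k$, as one sees by folding the segment at the chosen mirrors.

Let $X\in\tilde\SC(C,C')$, with $n(g)$ maximal on its support. Since $\tilde f_{C',gC}$ is monic in $h$ with coefficients in $\La$, we have $x_g\in\tilde f_{C',gC}\Delta_g^{-1}\La[h]$. Subtract a multiple of $\tilde b_g$ and repeat. This shows that the $\tilde b_g$ are a $\La[h]$-basis of \eqref{eq:div}. Setting $h=0$ maps \eqref{eq:div} onto $\SC(C,C')$, and the images $b_g$ are independent by triangularity.
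\end{proof}

If the labels are real, the proposition and its proof are valid over $\R$.

\subsection{Galois orders}
Suppose that $G=\SM\rtimes K$, where $K$ is finite and stabilizes a chamber $C$. The choice $K=1$ is always possible. Put $e_K=|K|^{-1}\sum_{k\in K}k$ and $\Ga=\La^K$.

\begin{Definition}\label{def:order}
The \emph{hyperplane Galois order} of these data is $\SU=e_K\,\SC(C,C)\,e_K$.
\end{Definition}

It is a subring of $e_K(L\ast G)e_K\cong(L\ast\SM)^K$. It spans this ring over $L^K$ by Proposition \ref{prp:basis}, and it preserves $\Ga$. So it is a principal Galois $\Ga$-order by \cite[Lem.~2.7(iv), Cor.~2.23]{H}.

\begin{Example}
Let $K$ be a Weyl group and $\SM$ a coweight lattice containing the coroots. Let $\SR$ consist of the reflections in the hyperplanes $\al=k$, for roots $\al$ and $k\in\Z$. Let $\Xi$ be any finite $K$-invariant multiset of nonzero linear forms that are integral on $\SM$, with invariant parameters $m_\ph\in\C$. Take the functions $\ph+k+\delta$ with labels $\ph+k+m_\ph$, where $\ph\in\Xi$, $k\in\Z$, and $\delta\in(0,1)$ is a fixed irrational number. Let $C$ contain $0$. For minuscule $\mu$, the order $\SU$ contains the operator
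\[\sum_{\nu\in K\mu}\frac{\prod_{\ph\in\Xi}\prod_{1\le j\le\ph(\nu)}(\ph+m_\ph-j)}{\prod_{\al(\nu)>0}\al}\;t_\nu,\]
where $t_\nu$ is translation by $\nu$. This is an operator of the kind used in \cite[\S4]{H}.

If $\Xi$ is the multiset of nonzero weights of a representation, then $\SC$ is, up to conventions, the extended category of \cite[\S3]{W16}, and $\SU$ is the quantized Coulomb branch at $\hbar=1$. But $\Xi$ may equally be the single orbit $\{2x_i-x_j\mid i\ne j\}$ of $S_n$, which is not a character of $\mathrm{GL}_n$.
\end{Example}

\begin{Example}
Let $G$ be a finite reflection group and $\SA$ its set of roots, with $\ell_\al=\al-1$ and $f_\al=\al-k_\al$. Let $C$ be the chamber on which all positive roots exceed $1$. For a simple reflection $s$ one finds $-b_s-1=s-k_{\al_s}\partial_s$. Products of these operators have the leading terms in Proposition \ref{prp:basis}. So $\SC(C,C)$ is the graded Hecke algebra with parameters $k_\al$.
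\end{Example}

\section{Gelfand-Zeitlin modules}\label{sec:local}

Fix $\la\in V_\C$. Let $\GZ_\la(\SC)$ be the category of linear functors $M$ on $\SC$ such that $\La$ is locally finite on each $M(C)$, with weights in $G\la$.

The stabilizer $G_\la$ is finite. So is $\SA_\la=\{a\mid f_a(\la)=0\}$, by \eqref{A1}. The data $(G_\la,\SR\cap G_\la,\SA_\la)$ define a category $\SC_\la$. Take $\RE\la$ as the origin of $V$, and identify $\La$ with polynomials in $x-\la$. Then $G_\la$ acts linearly, and the label of $a\in\SA_\la$ is the linear part $\ph_a$ of $\ell_a$. Write $G_\la=W\rtimes\Omega$, where $W=\langle\SR\cap G_\la\rangle$ and $\Omega$ is the stabilizer of the dominant cone of $W$.

\begin{Definition}
Let $W$ be a finite reflection group, and let $\{\ell_a\}$ be a finite invariant multiset of nonconstant affine functions satisfying \eqref{A2}. The \emph{chamber algebra} $A$ is the sum of all morphism spaces of the category defined by $W$, all its reflections, and the labels $\ph_a$, with coefficients in $R=\R[V]$.
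\end{Definition}

The algebra $A$ acts faithfully on $\bigoplus_CR$. Placing $1$ in degree $-|F(C)|$ in the summand $C$ gives a grading with
\[\deg w=0,\qquad\deg\partial_t=-2,\qquad\deg f_{C'C}=|F(C)\triangle F(C')|.\]
The algebra of $\SC_\la$ is $A_\la=(\C\otimes A)\rtimes\Omega$. It is finite over the central subalgebra $R^{G_\la}$, and $\deg b_g=d(g)$.

\begin{Proposition}\label{prp:local}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item Taking the generalized $\la$-weight spaces $M(C)_\la$ is an equivalence from $\GZ_\la(\SC)$ to the category of $A_\la$-modules on which linear forms are locally nilpotent.
\item The functor $M\mapsto e_KM(C)$ identifies $\GZ_\la(\SU)$ with a Serre quotient of $\GZ_\la(\SC)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i): Let $\hat\La$ be the completion of $\La$ at $\la$. For $X=\sum x_gg$ put $\pr X=\sum_{g\in G_\la}x_gg$. Then
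\begin{equation}\label{eq:pr}
\pr(XX')=\sum_{k\in G/G_\la}\pr(Xk)\pr(k^{-1}X').
\end{equation}
Right multiplication by $p\in\La$ multiplies $x_g$ by $g(p)$. For finitely many $g$, these multiplications generate a finite $\hat\La$-algebra. It is a product of local algebras indexed by the points $g^{-1}\la$. Hence $\hat\La\,\SC(C,C')$ is the direct sum of its parts supported on the cosets $G_\la g$. The part supported on $G_\la$ is $\hat\SC(C,C')=\hat\La\pr\SC(C,C')$, and these spaces form a category.

For $v\in M(C)_\la$, the map $X\mapsto(Xv)_\la$ extends $\hat\La$-linearly. It kills the other parts, since on each of them some $p$ with $p(\la)=0$ acts bijectively from the right. By \eqref{eq:pr}, the spaces $M(C)_\la$ form a $\hat\SC$-module. The inverse functor sends $N$ to
\[M(C)=\bigoplus_{k\in G/G_\la}k\otimes N(k^{-1}C),\qquad X(k\otimes v)=\sum_{k'\in G/G_\la}k'\otimes\pr(k'^{-1}Xk)v.\]

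It remains to show that $\hat\SC(C,C')=\hat\La\,\SC_\la(C,C')$, where on the right a chamber stands for the $\SA_\la$-chamber containing it. The generators of $\SC$ are permuted by conjugation, up to sign. So by \eqref{eq:pr}, for the inclusion $\subseteq$ it suffices to consider $\pr(Xg)$ with $X$ a generator and $g\in G$. The labels outside $\SA_\la$ are units of $\hat\La$, and so is $\al_t$ for $t\notin G_\la$. Hence $\pr(Xg)$ is a morphism of $\hat\La\,\SC_\la$ in each case.

Conversely, the wall-crossing operators of $\SC_\la$ are unit multiples of those of $\SC$. In particular, chambers lying in one $\SA_\la$-chamber are isomorphic in $\hat\SC$. An $\SA_\la$-chamber that meets the mirror of $t$ contains a chamber that meets it, by \eqref{A2}. So $\hat\SC$ contains all generators of $\SC_\la$.

\smallskip\noindent
(ii): This is truncation by an idempotent. Its left adjoint $\SC(C,-)e_K\otimes_{\SU}-$ preserves the categories $\GZ_\la$, because $\La X\La$ is a finite bimodule supported on graphs of elements of $G$.
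\end{proof}

\section{Hodge-Riemann cones}

\subsection{Potentials}
A \emph{Poincar\'e space of weight $n$} is a finite-dimensional real graded space $M$, living in degrees $i\equiv n\pmod2$, with a nondegenerate symmetric form $Q$ that pairs $M^i$ with $M^{-i}$. Let a real vector space $E$ act on $M$ by commuting self-adjoint operators of degree $2$.

A self-adjoint operator $\eta$ of degree $2$ \emph{satisfies HL} if $\eta^d:M^{-d}\to M^d$ is bijective for all $d\ge0$. It \emph{satisfies HR} if moreover
\[(-1)^{(n-d)/2}Q(a,\eta^da)>0\qquad\text{for all }0\ne a\in M^{-d}\cap\ker\eta^{d+1}.\]
If $\eta$ satisfies HL, it lies in an $\mathfrak{sl}_2$-triple $(\eta,H,Y)$, where $H$ is the degree operator. Put $\sigma=e^\eta e^{-Y}e^\eta$ and
\[(a,b)_\eta=(-1)^{(n+i)/2}Q(a,\sigma b),\qquad b\in M^i.\]
For $a\in M^{-d}\cap\ker\eta^{d+1}$ we have $\sigma(\eta^ja/j!)=(-1)^j\eta^{d-j}a/(d-j)!$. So this form is symmetric and nondegenerate, and it is positive definite iff $\eta$ satisfies HR. Thus HR is open and closed in the set where HL holds. It is also stable under tensor products.

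Assume that $\eta\in E$ satisfies HR. Let $T$ be a map of degree $k$ from a space of weight $n$ to one of weight $n'$, with transpose $T^t$ for the forms $Q$. Then $T^\dagger=(-1)^{(n'-n+k)/2}\sigma^{-1}T^t\sigma$. If $T^t$ commutes with $\eta$, it is a highest weight vector of weight $k$, so $\sigma^{-1}T^t\sigma=(\ad Y)^kT^t/k!$. In particular
\begin{equation}\label{eq:adjx}
x^\dagger=-\tfrac12[Y,[Y,x]]\quad(x\in E),\qquad\eta^\dagger=Y.
\end{equation}
Let $N\subseteq M$ be a graded $E$-stable subspace, and let $\pi$ be the projection onto $N$ that is orthogonal for $(\ ,\ )_\eta$. Using fixed bases, define
\[\Phi(\eta)=\sum_{d>0}d\,\log\big|\det(\eta^d:M^{-d}\to M^d)\big|,\qquad\Psi(\eta)=-\log\det\big((\ ,\ )_\eta|_N\big).\]
We write $d\Phi(x)$ for the derivative at $\eta$ in the direction $x$.

\begin{Lemma}\label{lem:potential}
Let $\eta\in E$ satisfy HR. Let $x\in E$ and put $\theta=[x,Y]$.
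\begin{enumerate}[{\rm (i)}]
\item $d\Phi(x)=\tr(Yx)$ and $d^2\Phi(x,x)=-\|x\|^2$.
\item $d\Psi(x)=\tr(\pi\theta)$ and $d^2\Psi(x,x)=-\|(1-\pi)\theta\pi\|^2-\|\pi x(1-\pi)\|^2$.
\item $d\Phi(\eta)=\frac12\tr H^2$ and $d\Psi(\eta)=\tr(H|_N)=\|\pi\eta(1-\pi)\|^2$.
\item The component $\SK\ni\eta$ of the HR locus in $E$ is an open convex cone. For $x\in\overline\SK$ we have $d\Phi(x)\ge0$ and $d\Psi(x)\ge0$.
\item Let $\eta$ also satisfy HR on a space $M'$ of weight $n-1$, with a graded $E$-stable subspace $N'$. Let $u:M\to M'$ and $v:M'\to M$ be mutually transposed $E$-linear maps of degree $1$, with $uN\subseteq N'$ and $vN'\subseteq N$. If $vu$ and $uv$ are both given by $\ph\in E$, then
\[d\Phi(\ph)\ge d\Phi'(\ph),\qquad d\Psi(\ph)\ge d\Psi'(\ph).\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i): We have $[\theta,\eta]=2x$. So to first order $\eta+tx$ is the conjugate of $\eta$ by $1+t\theta/2$. Hence $d\Phi(x)=\frac12\tr(H\theta)=\tr(Yx)$. Also $\dot Y=\frac12[\theta,Y]=-x^\dagger$ by \eqref{eq:adjx}, which gives the second derivative.

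\smallskip\noindent
(ii): The element $\theta$ has weight zero in a representation of dimension at most $3$, so $\sigma\theta=-\theta\sigma$. Hence $\dot\sigma=-\sigma\theta$, and the derivative of $(a,b)_\eta$ is $-(a,\theta b)_\eta$. In particular $\theta^\dagger=\theta$ and $d\Psi(x)=\tr(\pi\theta)$. Since $\dot\theta=-[x,x^\dagger]$, a second differentiation gives
\[-d^2\Psi(x,x)=\tr(\pi\theta^2)-\tr(\pi\theta\pi\theta)+\tr(\pi[x,x^\dagger]).\]
The first two terms give $\|(1-\pi)\theta\pi\|^2$. As $x\pi=\pi x\pi$, the last is $\|\pi x\|^2-\|x\pi\|^2=\|\pi x(1-\pi)\|^2$.

\smallskip\noindent
(iii): Take $x=\eta$, so that $\theta=H=[\eta,\eta^\dagger]$.

\smallskip\noindent
(iv): Convexity is known \cite[Prop.~1.2.2]{KK87}, and also follows from (i). Indeed, $\Phi$ is concave on segments in $\SK$ and tends to $-\infty$ at the boundary. So the set of pairs in $\SK\times\SK$ joined by a segment in $\SK$ is open and closed.

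For $x\in\SK$, the function $\Phi(\eta+tx)=\frac12\tr H^2\cdot\log t+\Phi(x+\eta/t)$ is concave and bounded below as $t\to\infty$. Hence it is nondecreasing. The same argument applies to $\Psi$, by (ii) and (iii).

\smallskip\noindent
(v): The formula for adjoints gives $u^\dagger=[Y,v]$ and $v^\dagger=-[Y,u]$. Therefore
\[d\Phi(\ph)-d\Phi'(\ph)=\tr([Y,v]u)=\|u\|^2.\]
Moreover $[\ph,Y]$ equals $vv^\dagger-u^\dagger u$ on $M$ and $v^\dagger v-uu^\dagger$ on $M'$. Therefore
\[d\Psi(\ph)-d\Psi'(\ph)=\|\pi v(1-\pi')\|^2+\|\pi'u(1-\pi)\|^2.\qedhere\]
\end{proof}

For $p\in E$ and $k\ge0$, the $k$th \emph{layer} of $p$ is $\ker p^{k+1}/(\ker p^k+p\ker p^{k+2})$. We give the class of $a\in M^i$ degree $i+k$, which is the center of the Jordan block generated by $a$. With the form $Q(a,p^kb)$ the layer is a Poincar\'e space of weight $n-k$. The operator $p$ satisfies HL iff all its layers lie in degree zero.

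\begin{Lemma}[{\cite[Cor.~1.11]{AHL}}]\label{lem:layers}
Let $p,x\in E$. If $p+\ep x$ satisfies HR for all small $\ep>0$, then $x$ satisfies HR on every layer of $p$.
\end{Lemma}

This is the cited result for the cone $\{ap+bx\mid0<b<\ep_0a\}$ and the subalgebra generated by $p$. It goes back to the theory of degenerating Hodge structures \cite{CKS}.

\subsection{Mirrors}
Now suppose that $E=E^s\oplus\R\al$ and $M=M^s\oplus\al M^s$. We assume that $M^s$ is graded and stable under $E^s$ and $\al^2$, that $\al$ is injective on $M^s$, and that both summands are isotropic. With degrees raised by one and the form $Q(a,\al b)$, the space $M^s$ has weight $n-1$. The layers of any $p\in E^s$ decompose in the same way. If $M\ne0$, no element of $E^s$ satisfies HL on $M$, since the lowest degree of $M$ lies in $M^s$ and the highest in $\al M^s$.

For $\eta=p+c\al$ with $p\in E^s$ and $c>0$, define
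\[\eta_z(a+\al b)=(pa+zc^2\al^2b)+\al(ca+pb),\qquad a,b\in M^s.\]
The map $S_\ep(a+\al b)=a+\ep\al b$ multiplies $Q$ by $\ep$, and
\begin{equation}\label{eq:scale}
S_\ep\,\eta_{\ep^2}\,S_\ep^{-1}=p+\ep c\al.
\end{equation}
The pair $(M,\eta_0)$ is the tensor product of $(M^s,p)$ with the two-dimensional Lefschetz module. By the Clebsch-Gordan rule, $\eta_0$ satisfies HL, respectively HR, iff $p$ does so on $M^s$.

\begin{Definition}
The element $\eta$ is \emph{anchored} if $\eta_z$ satisfies HR for all $z\in[0,1]$.
\end{Definition}

Equivalently, $p$ satisfies HR on $M^s$ and $p+\ep c\al$ satisfies HR on $M$ for $0<\ep\le1$. By compactness, being anchored is preserved by small perturbations of all the data.

\begin{Lemma}\label{lem:mirror}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item If $y\in E^s$ and $\al+cy$ satisfies HR for all $c\ge0$, then $y$ acts as zero.
\item If $M\neq0$ and a component $\SK$ of the HR locus has an anchored element, then all its elements are anchored.
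\item Suppose that $\al^2$ acts as a quadratic form in elements of $E^s$. Let $p\in E^s$, and suppose that $p'+\ep\al$ satisfies HR whenever $p'\in E^s$ is near $p$ and $\ep>0$ is small. Then $p$ satisfies HR on $M^s$.
\item If $\eta$ is anchored and $N=N^s\oplus\al N^s$ with $N^s\subseteq M^s$, then $d\Psi(\al)\le0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i): The map $S_{-1}$ conjugates $\al+cy$ to $-(\al-cy)$. So $\Phi(\al+cy)$ is an even function of $c$. It is concave, hence nonincreasing for $c\ge0$. It is also the logarithm of the absolute value of a polynomial, so it is constant. Now use Lemma \ref{lem:potential}(i).

\smallskip\noindent
(ii): Let $p_0+c_0\al\in\SK$ be anchored, and let $\eta=p_1+c_1\al\in\SK$. Then $c_1>0$, because $\SK$ misses $E^s$. Put $p_r=(1-r)p_0+rp_1$. Let $r\in(0,1]$ be maximal such that $p_{r'}$ satisfies HR on $M^s$ for all $r'<r$. For such $r'$, the element $p_{r'}+\ep\al$ satisfies HR for small $\ep$, locally uniformly in $r'$, by \eqref{eq:scale}. It lies in $\SK$ by connectedness. Hence $p_0,p_r\in\overline\SK$.

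Put $y=p_0-p_r$. Then $p_r-p_1=c'y$ with $c'\ge0$. For $c\ge0$ and small $\ep>0$,
\[p_r+\ep(c_1\al+cy)=p_r+\ep\big(\eta-p_r+(c+c')(p_0-p_r)\big)\in\SK.\]
By Lemma \ref{lem:layers} and (i), $y$ acts as zero on the layers of $p_r$ in $M$. On the other hand, $p_r+\ep y$ satisfies HR on $M^s$. So $y$ satisfies HL on the layers of $p_r$ in $M^s$, again by Lemma \ref{lem:layers}. These layers therefore lie in degree zero. Thus $p_r$ satisfies HL on $M^s$, and HR by continuity.

Since HR is open, $r=1$. Finally $p_1+\ep c_1\al\in\SK$ for $0<\ep\le1$, by convexity.

\smallskip\noindent
(iii): By Lemma \ref{lem:layers}, $\al+y$ satisfies HR on the layers of $p$ for every $y\in E^s$. By (i), $E^s$ acts as zero on them, and hence so does $\al^2$. As $\al$ satisfies HL, the layers lie in degrees $-1,0,1$. So the layers of $p$ in $M^s$ lie in degree zero. Thus $p$ satisfies HL on $M^s$, and HR follows from \eqref{eq:scale} as $\ep\to0$.

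\smallskip\noindent
(iv): By \eqref{eq:scale}, $(S_\ep a,S_\ep b)_{p+\ep c\al}=\ep(a,b)_{\eta_{\ep^2}}$. Also $\det(S_\ep|_N)^2=\ep^{\dim N}$. So the Gram determinants on $N$ for $p+\ep c\al$ and for $\eta_{\ep^2}$ are equal. Hence $\Psi(p+\ep c\al)$ is a smooth function of $\ep^2\in[0,1]$. It is concave in $\ep$, with derivative zero at $\ep=0$, so it is nonincreasing.
\end{proof}

\section{The decomposition theorem for chamber algebras}

\subsection{Adding a variable}\label{sec:flavor}
Let $A$ be a chamber algebra. It depends only on the multiset $\{\ell_a\}$, which we split into $W$-orbits of functions. Put $\tilde V=V\oplus\R$, let $h$ be the last coordinate, and let $E=\tilde V^*$. The group $W$ fixes $h$.

Let $\tilde A$ be the chamber algebra of the functions $\ell_a+h+\delta_a$ on $\tilde V$. Here the $\delta_a$ are small, constant on orbits, and chosen so that all walls are distinct. The labels are $\tilde\ph_a=\ph_a+h$.

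Every set $F(C)$ for $A$ also occurs for $\tilde A$. The morphisms of $\tilde A$ satisfy the conditions in \eqref{eq:div}, which involve only these sets and the labels, and they include the elements $\tilde b_g$. So by the proof of Proposition \ref{prp:basis}, $A=e\tilde Ae/(h)$, where $e$ is the idempotent of the chambers of $A$. We work with $\tilde A$ until the end of this section.

Let $\al_s$ be the simple roots and $\tilde V_+=\{\al_s>0\text{ for all }s\}$. A chamber is \emph{dominant} if it meets $\tilde V_+$. Every chamber is $W$-conjugate to a dominant one, and for small $\delta_a$ the dominant chambers of $A$ stay dominant. A form $\eta\in E$ is \emph{dominant} if $\langle\eta,\al_s\rangle>0$ for all $s$. It is \emph{positive} if it lies in $\sum_s\R_{>0}\al_s$. A dominant form in the span of the roots is positive.

\begin{Lemma}\label{lem:divergence}
Let $X_C\in\tilde V$ be given for each dominant chamber $C$. Assume that:
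\begin{enumerate}[{\rm (a)}]
\item $\tilde\ph_a(X_C)\ge\tilde\ph_a(X_{C'})$ whenever $F(C)=F(C')\sqcup\{a\}$;
\item $\al_s(X_C)\le0$ whenever $sC=C$;
\item there is an open set $T\subseteq E$, containing a positive form, such that $\psi(X_C)\ge0$ for all $\psi\in T$ and all $C$.
\end{enumerate}
Then $X_C=0$ for all $C$.
\end{Lemma}

\begin{proof}
A positive form is strictly positive on the closure of $\tilde V_+$, except on $\tilde V^W$, where it vanishes. As $T$ is open, each nonzero vector of that closure is therefore positive for some $\psi\in T$. By compactness there are $\psi_1,\ldots,\psi_k\in T$ such that $\chi=\max(0,r-\max_i\psi_i)$ has bounded support in $\tilde V_+$ for every $r$. The divergence theorem gives
\[\sum_C\int_{C\cap\tilde V_+}d\chi(X_C)=\sum_C\int_{\partial(C\cap\tilde V_+)}\chi\,\langle X_C,\nu\rangle,\]
where $\nu$ is the outer unit normal.

The right side is nonnegative. Indeed, on a facet between $C$ and $C'$ as in (a), the outer normal of $C$ is a positive multiple of $\tilde\ph_a$, so the two contributions have nonnegative sum. Every other facet lies in the mirror of some $s$. There $sC=C$ and $\nu=-\al_s$, so (b) applies.

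If some $X_C\ne0$, then $\psi_i(X_C)>0$ for all $i$, since $T$ is open. The left side is then negative for large $r$.
\end{proof}

\subsection{Self-dual modules}
A graded $\tilde A$-module $M$ is \emph{self-dual} if each $M(C)$ is a Poincar\'e space of weight $n_0+|F(C)|$, for a fixed $n_0$, such that:
\begin{itemize}
\item polynomials and the $\partial_t$ are self-adjoint;
\item $f_{CC'}$ is the transpose of $f_{C'C}$;
\item $w\in W$ multiplies the forms by $\det w$.
\end{itemize}
The orthogonal complement of a submodule is then a submodule. The layers of the central element $h$ are again self-dual modules.

If $F(C)=F(C')\sqcup\{a\}$, then $u=f_{C'C}$ and $v=f_{CC'}$ are as in Lemma \ref{lem:potential}(v), with $\ph=\tilde\ph_a$. If $sC=C$, the relation $1=s+\al_s\partial_s$ gives $M(C)=M(C)^s\oplus\al_sM(C)^s$. The same holds for every submodule, so Lemma \ref{lem:mirror} applies.

We say that $\eta$ satisfies HR on $M$ if it does so on $M(C)$ for every dominant $C$. It is \emph{anchored on $M$} if in addition it is anchored on $M(C)$ for each simple reflection $s$ with $sC=C$.

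\begin{Proposition}\label{prp:rigid}
Let $M$ be self-dual and let $\eta^*$ be dominant and anchored on $M$. If $\eta$ is dominant and $\eta^*-\eta$ is positive, then $\eta$ satisfies HR on $M$.
\end{Proposition}

\begin{proof}
For dominant $C$ let $\SK_C$ be the component of the HR locus of $M(C)$ containing $\eta^*$. Put $\SK=\bigcap_C\SK_C$, and suppose that $\eta\notin\SK$. We may replace $\eta$ by the first point outside $\SK$ on the segment from $\eta^*$.

Some potential $\Phi_C$ tends to $-\infty$ as we approach $\eta$. So there are points $\eta^{(j)}\to\eta$ on the segment at which $r_j=\max_C|d\Phi_C|$ tends to infinity. After passing to a subsequence, the vectors $d\Phi_C/r_j\in E^*=\tilde V$ converge to vectors $X_C$, not all zero. We check the hypotheses of Lemma \ref{lem:divergence}.

Condition (a) follows from Lemma \ref{lem:potential}(v). By parts (iii) and (iv) of that lemma, $X_C$ vanishes on $\eta$ and is nonnegative on $\overline\SK_C$. So (c) holds with $T=\SK+\R\eta$, which contains $\eta^*-\eta$.

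For (b), let $sC=C$ and $M(C)\neq0$. Write $\eta=p+c\al_s$ with $p\in E^s$. Here $c>0$, as $\eta$ is dominant. Each $\eta^{(j)}$ is anchored by Lemma \ref{lem:mirror}(ii), so $p\in\overline\SK_C$. Hence $c\,\al_s(X_C)=-p(X_C)\le0$.

Thus all $X_C$ vanish, a contradiction.
\end{proof}

\begin{Proposition}\label{prp:ss}
Let $M$ be self-dual. Suppose that every dominant form satisfies HR on $M$, and that the sum of the squares of an orthonormal basis of $E$ acts as zero. Then $M$ is semisimple, and every dominant form satisfies HR on every graded submodule.
\end{Proposition}

\begin{proof}
Fix a dominant $\eta$. It is anchored on $M$ by Lemma \ref{lem:mirror}(iii). Let $N$ be a graded submodule, and let $X_C$ be the derivative at $\eta$ of the potential $\Psi$ of $N(C)\subseteq M(C)$.

Conditions (a), (b) and (c) of Lemma \ref{lem:divergence} follow from Lemmas \ref{lem:potential}(v), \ref{lem:mirror}(iv) and \ref{lem:potential}(iv), with $T$ the cone of dominant forms. So $X_C=0$. By Lemma \ref{lem:potential}(iii), $\pi\eta(1-\pi)=0$. This says that $N(C)$ is stable under $Y=\eta^\dagger$.

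Hence $N(C)$ is an $\mathfrak{sl}_2$-submodule. So $Q$ is nondegenerate on it, and $\eta$ satisfies HR there. This holds for dominant $C$, so $Q$ is nondegenerate on $N(C)$ for all $C$ by conjugation. Therefore $M=N\oplus N^\perp$.
\end{proof}

\subsection{Deformed polynomial representations}
Let $y\in V$ and $n\ge1$. Let $R_y$ be the quotient of $R[h]$ by the elements $p-p(y)h^k$, for $p\in R^W$ homogeneous of polynomial degree $k$. It is a Frobenius algebra of rank $|W|$ over $\R[h]$, with trace
\[\tau=\Big(\prod_{\al>0}\al\Big)^{-1}\sum_{w\in W}\det(w)\,w.\]
Put $f_C=h^n\prod_{a\in F(C)}\tilde\ph_a$. For $y$ near $0$ this element is invertible in $R_y[h^{-1}]$. Define
\[M_{n,y}(C)=R_y/(f_C),\qquad Q_C(a,b)=\Res_{h=0}\tau(ab/f_C).\]
This is a Poincar\'e space of weight $n_C=\ell(w_0)+n+|F(C)|-1$, where $w_0$ is the longest element of $W$ and $1$ is placed in degree $-n_C$. Its dimension is $|W|(n+|F(C)|)$, and it depends continuously on $y$.

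The generators of $\tilde A$ preserve the ideals $(f_C)$. The form $Q_{C'}(f_{C'C}a,b)$ involves only $F(C)\cap F(C')$, and $\tau(b\,\partial_ta)=\tau(a\,\partial_tb)$. So $M_{n,y}$ is a self-dual $\tilde A$-module. The module in \eqref{eq:intro} is $eM_{1,0}$.

\begin{Proposition}\label{prp:layers}
Fix $n$ and let $y$ be sufficiently near $0$. Then the layers of $h$ in $M_{n,y}$ are semisimple, and every dominant form satisfies HR on each of their graded submodules.
\end{Proposition}

\begin{proof}
By \cite{EW}, applied to $w_0$, every dominant form satisfies HR on $\bar R$ for the pairing $\tau(ab)$. Fix a dominant $\rho$ in the span of the roots. The invariant quadratic form acts as zero on $\bar R$. So $\rho$ is anchored on $\bar R$ for every $s$, by Lemma \ref{lem:mirror}(iii).

First let $y=0$. Dividing the linear forms on $V$ by $t>0$ turns $h+t\rho$ into $h+\rho$, and $f_C$ into $h^n\prod(\ph_a/t+h)$. It multiplies $Q_C$ by a positive number. As $t\to\infty$ these spaces converge to the tensor product $\bar R\otimes\R[h]/(h^{n+|F(C)|})$, on which $h+\rho$ satisfies HR and is anchored. So $\eta^*=h+t\rho$ is anchored on $M_{n,0}$ for some large $t$. It is then anchored on $M_{n,y}$ for all $y$ near $0$.

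Let $\eta$ be dominant, with component $\eta'$ in the span of the roots. The $W$-invariant linear forms act as multiples of $h$, so $h+\ep\eta$ acts as $(1+c\ep)h+\ep\eta'$ for some $c\in\R$. By Proposition \ref{prp:rigid} it satisfies HR on $M_{n,y}$ for small $\ep>0$.

By Lemma \ref{lem:layers}, $\eta$ satisfies HR on the layers of $h$. The sum of the squares of an orthonormal basis of $E$ acts as a multiple of $h^2$, hence as zero on the layers. Now apply Proposition \ref{prp:ss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}]
All three statements pass from $\tilde A$ to $e\tilde Ae/(h)=A$. So we prove them for $\tilde A$.

\smallskip\noindent
(i)(ii): By Proposition \ref{prp:layers} and conjugation by $W$, it remains to show that every simple module occurs. A primitive idempotent of degree zero acts nontrivially on $\bigoplus_CR[h]$. By Nakayama's lemma over $R^W[h]$, it acts nontrivially on $\bigoplus_C\bar R=M_{1,0}/hM_{1,0}$. The images of the submodules $\ker h^{k+1}$ filter this module, with subquotients the layers $N_k$.

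\smallskip\noindent
(iii): By (ii), a graded simple module has exactly one normalized shift, namely the one that satisfies HL. Let $e_1,e_2$ be primitive idempotents of degree zero, and let $S_i$ be the normalized simple module with $e_iS_i\ne0$. The space $e_iS_i$ lies in a single degree $d_i$. We must show that a homogeneous element $X\in e_2(\rad\tilde A)e_1$ with $\deg X\le d_2-d_1$ is zero.

Let $M=M_{n,y}$ be as in Proposition \ref{prp:layers}. Its layers are sums of normalized simple modules. So every Jordan block of $h$ in $e_iM$ is centered in degree $d_i$. After a shift by $d_i$, the space $e_iM$ is therefore an $\mathfrak{sl}_2$-module with raising operator $h$.

The map $X:e_1M\to e_2M$ commutes with $h$. So it is a highest weight vector, of weight $\deg X+d_1-d_2\le0$, if it is nonzero. If the weight is negative, $X$ acts as zero. If the weight is zero, $X$ is a map of $\mathfrak{sl}_2$-modules and is determined by its action on the layers. That action is zero, because the layers are semisimple. So $X$ kills $M$ in both cases.

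Suppose that $X\ne0$. Then $X$ sends some homogeneous element of $\bigoplus_CR[h]$ to an element with a nonzero component $b$. Choose $n$ larger than the polynomial degree of $b$. Then choose $y$ sufficiently near $0$ with $b(y,1)\ne0$. The polynomial $b$ is nonzero in $R_y$, and hence in $M_{n,y}$ for degree reasons. This is a contradiction.
\end{proof}

\section{Simple modules and their multiplicities}

\begin{proof}[Proof of Theorem \ref{thm:I}]
In characteristic zero, $\rad A_\la$ is generated by $\rad A$. So every graded simple $A_\la$-module is a summand of a module induced from a simple $A$-module, and its projective cover is a summand of an induced projective. Hard Lefschetz passes to summands and is preserved by twisting with $\Omega$. Hence the hard Lefschetz statement in Theorem \ref{thm:II}(ii), and all of Theorem \ref{thm:II}(iii), hold for $A_\la$.

A simple module on which linear forms are locally nilpotent factors through the finite-dimensional graded algebra $A_\la/R_+^{G_\la}A_\la$. So it has a grading.

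\smallskip\noindent
(i): By Proposition \ref{prp:local}, $\GZ_\la(\SU)$ is equivalent to the category of locally nilpotent modules over
\[B=\operatorname{End}\Big(\bigoplus_SP_S\Big)^{\mathrm{op}},\]
where $S$ runs over the normalized simple modules that survive in the quotient. By Theorem \ref{thm:II}(iii), $B$ has no negative degrees, and $B^0$ is spanned by the identity maps of the $P_S$.

\smallskip\noindent
(ii): By Proposition \ref{prp:local}, $S_\la$ is zero or a component of a simple $A_\la$-module. In the coordinates of Section \ref{sec:local}, $\eta$ is the form $\langle\xi,\cdot\rangle$. Apply Theorem \ref{thm:II}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:III}]
(i): The statement about $c_{SS'}$ is Theorem \ref{thm:II}(iii). Let $P_C$ be the projective module of the chamber $C$. As $m_S(C)$ is symmetric, $[P_C]=\sum_Sm_S(C)[P_S]$. So the left side of \eqref{eq:gram} is $\dim_q\Hom(P_C,P_{C'})$. By Proposition \ref{prp:basis} this is also the right side, which is symmetric in $C$ and $C'$ under $g\mapsto g^{-1}$.

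Give the Grothendieck group of graded projectives the $\Z[q^{\pm1}]$-bilinear form with matrix $(c_{SS'})$. Give it the duality that fixes each $[P_S]$ and inverts $q$. This duality fixes each $[P_C]$. Let $x=\sum x_S(q)[P_S]$ be nonzero and self-dual, and let $q^{-k}$ be the lowest power occurring in the $x_S$. Then $k\ge0$. The lowest term of $(x,x)$ is $q^{-2k}$ times the sum of the squares of the coefficients of $q^{-k}$. So $(x,x)\in1+q\Z[[q]]$ forces $x=\pm[P_S]$ for some $S$.

\smallskip\noindent
(ii): Apply the last computation to $x=[P_C]$ and compare with \eqref{eq:gram}.

\smallskip\noindent
(iii): The formula for $b_g$ involves only the labels and a sequence of sets $F(C_i)$. So it gives a basis at every parameter, and the structure constants vary continuously.

Fix a parameter. Decompose the identity of each chamber into orthogonal primitive idempotents $e_i$ of degree zero. The degree zero part of $A_\la$ is finite-dimensional, so these idempotents extend continuously to nearby parameters. The graded dimensions of the spaces $e_iA_\la e_j$ are constant there.

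By (i), $e_iA_\la e_i$ has no negative degrees and is one-dimensional in degree zero. So $e_i$ stays primitive. An isomorphism between shifts of $A_\la e_i$ and $A_\la e_j$ persists, since invertibility is open. If there is none at the given parameter, then by (i) all products in $e_iA_\la e_jA_\la e_i$ have positive degree. This depends only on the graded dimensions, so there is none nearby either.

Hence the decomposition of every $P_C$ is locally constant. So are the number of simple modules and the polynomials $m_S(C)$.
\end{proof}

\end{document}
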